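# A Complete List of the Sources of Superlinearity in Davenport-Schinzel Sequences

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\mathrm{Ex}(\sigma,n)$ be the maximum length of a regular sequence on $n$ symbols that has no subsequence isomorphic to $\sigma$. We determine exactly which $\sigma$ satisfy $\mathrm{Ex}(\sigma,n)=O(n)$. The minimal superlinear forbidden subsequences are
$$ababa,\quad abcacbc,\quad abcadcdbd,\quad abcadcedebe,\quad\ldots$$
and their reversals, and each of them has extremal function $\Theta(n\alpha(n))$, where $\alpha$ is the inverse-Ackermann function. In particular there are infinitely many, which answers a question of Klazar. It also follows that every $\mathrm{Ex}(\sigma,n)$ is either $O(n)$ or $\Omega(n\alpha(n))$, that repeating letters preserves linearity, and that linearity can be decided in polynomial time.

# 1 Introduction

A generalized Davenport-Schinzel sequence is one that avoids a fixed forbidden subsequence $\sigma$. The extremal function $\mathrm{Ex}(\sigma,n)$ of such sequences is always nearly linear: Klazar [8] proved the bound $n2^{\alpha(n)^{O(1)}}$. It need not be linear, since Hart and Sharir [6] proved that $\mathrm{Ex}(ababa,n)=\Theta(n\alpha(n))$. We call $\sigma$ *linear* if $\mathrm{Ex}(\sigma,n)=O(n)$ and *superlinear* otherwise. Subsequences of linear sequences are linear, so the boundary between the two classes is described by one set.

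**Definition 1.1** *$\Phi$ is the set of superlinear sequences, up to isomorphism, all of whose proper subsequences are linear.*

Adamec, Klazar, and Valtr [1] showed that $ababa$ is the only member of $\Phi$ on two symbols. Klazar [9] showed that $|\Phi|\ge2$ and later asked whether $\Phi$ is infinite [10]. Pettie [13] constructed an infinite antichain $\Psi$ of sequences with extremal function $\Omega(n\alpha(n))$, and deduced that $|\Phi|\ge5$. He then proved that $abcacbc\in\Phi$ and that a few further members exist [14]. In [16] he conjectured, informally, that every superlinear sequence contains $ababa$, $abcacbc$, or something "morally equivalent" to $abcacbc$.

To our knowledge, the only members of $\Phi$ identified so far are $ababa$, $abcacbc$, and the reversal of the latter (see [4]), and the infinitude of $\Phi$ has remained open. The obstacle has been a shortage of upper bounds. An antichain says little about $\Phi$ until its proper subsequences are known to be linear.

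**New Results.** For $k\ge0$ define
$$\tau_k \;=\; a_k\,b\;\;(a_{k-1}a_k)\,(a_{k-2}a_{k-1})\cdots(a_0a_1)\;\;a_0\,b\,a_0 ,$$
where the parentheses are only for readability. The sequences $\tau_0,\ldots,\tau_3$ are the four displayed in the abstract. We write $\bar\sigma$ for the reversal of $\sigma$.

**Theorem 1.2** $\Phi=\{\tau_k,\bar\tau_k : k\ge0\}$. *More precisely:*

1. *If $\sigma$ contains no $\tau_k$ and no $\bar\tau_k$, then $\mathrm{Ex}(\sigma,n)=O(n)$.*
2. *Otherwise $\mathrm{Ex}(\sigma,n)=\Omega(n\alpha(n))$.*
3. *For every $k$, $\mathrm{Ex}(\tau_k,n)=\Theta(n\alpha(n))$.*

Thus no forbidden subsequence has growth strictly between $n$ and $n\alpha(n)$, a possibility discussed in [13]. For each $r\ge3$ there are exactly two members of $\Phi$ on $r$ symbols, both of length $2r+1$, which answers Problem 1 of [4]. Since no $\tau_k$ has an immediate repetition, replacing letters of a linear sequence by runs keeps it linear. This settles the linear case of the doubling problem [10, 16]. Every sequence in which each symbol occurs at most twice is linear. Finally, Lemma 3.1 gives a polynomial time test for linearity.

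The new parts of Theorem 1.2 are (1) and the upper bound in (3) for $k\ge2$. The chained shape of $\tau_k$ is due to Pettie. For example, the members $abcaccbc$ and $abcadcddbd$ of $\Psi$ are $\tau_1$ and $\tau_2$ with one letter doubled. The construction behind (2) is his variant [14] of the Hart–Sharir construction, and we include its analysis for completeness. The only result we use without proof is the theorem of Hart and Sharir.

**Related Work.** The known linear sequences come from the composition rules of Klazar and Valtr [11] and from further families found by Pettie [14, 15], such as two concatenated permutations. For forbidden 0-1 matrices, whose rows are ordered, infinitely many minimal superlinear patterns exist [7, 18], and Geneson and Pettie [5] recently identified an explicit family. Those patterns have extremal function $\Theta(n\log n)$ and do not correspond to sequences.

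The decompositions in Sections 5 and 6 adapt the idea of the *delayed decomposition* of Bourneuf and Thomassé [3], which Bourneuf, Cocquet, Tang, and Thomassé [2] used to find interval minors in ordered graphs. Counting symbols of large multiplicity, rather than letters, follows Nivasch [12]. Section 6 also uses a charging scheme in the style of Tarjan [20] and a greedy partition due to Sharir [19].

# 2 Notation

We write $|\sigma|$ for the length of $\sigma$ and $\|\sigma\|$ for its number of symbols. A sequence *contains* $\sigma$ if it has a subsequence isomorphic to $\sigma$, and is *$\sigma$-free* otherwise. It is *$r$-regular* if equal letters are at distance at least $r$. Then $\mathrm{Ex}(\sigma,n)$ is the maximum length of a $\|\sigma\|$-regular, $\sigma$-free sequence on at most $n$ symbols. For a nonempty finite set $F$, we define $\mathrm{Ex}(F,n)$ by forbidding all members of $F$ and requiring the largest of their regularities. A *block* is a sequence of distinct symbols.

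Let $A_1(x)=2x$ and $A_i(x)=A_{i-1}^{(x)}(1)$, where the superscript denotes iteration. Let $\alpha(n)=\min\{i:A_i(3)\ge n\}$. The usual variants of $\alpha$ differ from this one by $O(1)$. We write $x^+$ for $\max(x,0)$ when $x$ is a number.

The following facts are standard.

**Lemma 2.1** *(i) For all $\sigma$ and $R$ there is a $B$ such that every $\|\sigma\|$-regular, $\sigma$-free sequence of length $B$ has more than $R$ symbols. (ii) A concatenation of blocks can be made $r$-regular by deleting at most $r-1$ letters from each block.*

**Proof:** For (i), take $B=\|\sigma\|\,|\sigma|\,2^R$ and cut the sequence into blocks of length $\|\sigma\|$. If there are at most $R$ symbols, then $|\sigma|$ blocks have the same alphabet, and together they contain $\sigma$. For (ii), scan the blocks in order. Delete from each one the symbols found among the last $r-1$ letters kept before it. □

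For upper bounds we work with set systems. A *system* $S$ of *width* $m$ is a finite family of subsets of $[m]$, with repetitions allowed. The subsets are *rows*, the elements of $[m]$ are *columns*, and $|S|$ is the sum of the sizes of the rows. A *copy* of $\sigma=s_1\cdots s_l$ consists of distinct rows $z_a$, one for each symbol $a$, and columns $x_1<\cdots<x_l$ with $x_i\in z_{s_i}$. A system with no copy of a member of $F$ is *$F$-free*.

To *contract* $S$ to disjoint intervals $I_1<\cdots<I_t$ is to replace each row $z$ by $\{j:z\cap I_j\ne\emptyset\}$. Contraction preserves $F$-freeness, as does deleting rows or elements. If a $\sigma$-free sequence is cut into $m$ intervals, the sets of intervals in which the various symbols appear form a $\sigma$-free system of width $m$.

**Definition 2.2** *$F$ is* thin *if there are positive integers $C,K$ such that every $F$-free system of width $m$ has at most $Km$ rows of size at least $C$.*

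**Lemma 2.3** *If $F$ is thin, then there are constants $C,K'$ such that every $F$-free system $S$ of width $m$ satisfies*
$$e(S):=\sum_{z\in S}(|z|-C)^+\le K'm .$$
*Moreover, $\mathrm{Ex}(F,n)=O(n)$.*

**Proof:** Take $C,K$ from Definition 2.2 and let $K'=3C^2K$. Choose a counterexample with $m$ minimum and then with $|S|$ minimum. Its nonempty rows all have size greater than $C$, so there are at most $Km$ of them. Also $e(S)=K'm+1$. Since $e(S)\le Km^2$, we have $K'<Km$ and $m>3$.

Any two adjacent columns lie together in more than $K'$ rows, for otherwise merging them would give a narrower counterexample. Hence the total number of maximal runs of consecutive columns in the rows is at most
$$|S|-(K'+1)(m-1)\le (K'm+1+CKm)-(K'+1)(m-1)\le 2CKm .$$
A run of length $\ell$ includes at least $\ell-C$ intervals of length $C$. So the number of pairs consisting of a row and an interval of length $C$ inside it is at least $|S|-2C^2Km>CKm$. Some interval of length $C$ therefore lies in more than $CK$ rows. Restricting $S$ to its $C$ columns contradicts thinness.

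Now let $\Sigma$ be regular and $F$-free on $n$ symbols. By Lemma 2.1(i) there is a constant $B$ such that $\Sigma$ can be cut into $m=\lfloor|\Sigma|/B\rfloor$ intervals, each having more than $K'$ symbols. The resulting system has $(K'+1)m\le|S|\le Cn+K'm$, so $m\le Cn$. □

# 3 The Forbidden Subsequences

An interval of positions in a sequence is *closed* if it includes the first occurrence of every symbol that appears in it. Let $J(x)$ be the shortest closed interval ending at position $x$. Borrowing a word from [13], we call positions $x<y<x'$ a *trap* if $x$ and $x'$ hold the same symbol and $y$ holds a different symbol that appears in $J(x)$.

**Lemma 3.1** *(i) In any occurrence of $\tau_k$, a closed interval that includes the second $a_0$ also includes the first $b$. (ii) A sequence contains some $\tau_k$ if and only if it has a trap.*

**Proof:** The interval in (i) includes the first $a_0$ of the occurrence. If it includes the first two $a_j$, where $j<k$, then it includes the second $a_{j+1}$, which lies between them, and hence also the first $a_{j+1}$. Finally, the first $b$ lies between the first two $a_k$. This proves (i), and shows that the last three letters of $\tau_k$ form a trap.

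Conversely, let $x<y<x'$ be a trap, with $a_0$ at $x$ and $b$ at $y$. Put $y_{-1}=x$ and let $y_0$ be the first occurrence of $a_0$. As long as $[y_j,x]$ is not closed, let $y_{j+1}<y_j$ be the leftmost occurrence of any symbol appearing in $[y_j,x]$, and let $a_{j+1}$ be that symbol. The process ends with $J(x)$, so there is a least $k$ such that $b$ appears in $[y_k,x]$.

For $1\le j\le k$, the symbol $a_j$ occurs strictly between $y_{j-1}$ and $y_{j-2}$. Indeed, it appears in $[y_{j-1},x]$, and if $j\geq 2$ the choice of $y_{j-1}$ prevents it from appearing in $[y_{j-2},x]$. By the choice of $k$, the symbol $b$ differs from $a_0,\ldots,a_k$ and occurs strictly between $y_k$ and $y_{k-1}$. These occurrences, together with $y_k,\ldots,y_0,x,y,x'$, spell $\tau_k$. □

Sequences without traps have a recursive structure, which drives the upper bound.

**Lemma 3.2** *Let $\rho$ be a nonempty sequence that contains no $\tau_k$, and let $q$ be its last symbol. Then, for some $t\ge1$, $\rho$ is a subsequence of*
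$$U_t\cdots U_2U_1\;q\,V_1\,q\,V_2\,q\cdots V_t\,q ,$$
*where the $U_iV_i$ are subsequences of $\rho$ whose alphabets are pairwise disjoint and exclude $q$.*

**Proof:** If $q$ occurs once, take $t=1$, $U_1q=\rho$, and $V_1$ empty. Otherwise let $x_1<\cdots<x_{t+1}$ be the occurrences of $q$. Put $J_i=J(x_i)$ for $i\le t$, and let $J_{t+1}$ be all of $\rho$. These intervals are nested, and $J_1=\{x_1\}$.

A symbol other than $q$ that appears in $J_i$ does not occur before $J_i$, since $J_i$ is closed. It does not occur after $J_i$ either, since this would form a trap with $x_i$ and $x_{t+1}$. So we may let $U_i$ be the part of $J_{i+1}$ to the left of $J_i$, and $V_i$ the part strictly between $x_i$ and $x_{i+1}$. □

**Lemma 3.3** *No proper subsequence of $\tau_k$ contains any $\tau_j$ or $\bar\tau_j$.*

**Proof:** Only $j<k$ is possible. The only symbol that occurs three times in $\tau_k$ is $a_0$, so an embedding must send $a_0$ to $a_0$. This excludes $\bar\tau_j$ for $j\ge1$, which has letters after its third $a_0$.

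An embedding of $\tau_j$ must send $b$ to $b$, the only letter between the last two $a_0$. Working leftward, it must send $a_1$ to $a_1$, then $a_2$ to $a_2$, and so on up to $a_j$. But the first $a_j$ precedes the first $b$ in $\tau_j$ and follows it in $\tau_k$. Since $\bar\tau_0=\tau_0$, this covers all cases. □

# 4 Superlinear Lower Bounds

Fix $c\ge4$. We define sequences $\Xi(i,j)$ made of blocks, each *live* or *dead*. The sequence $\Xi(1,j)$ is one live block of length $j$. For $i\ge2$, $\Xi(i,0)$ consists of $c$ empty live blocks.

For $i\ge2$ and $j\ge1$, let $\mathrm{Bot}=\Xi(i,j-1)$, let $L$ be its number of live blocks, and let $\mathrm{Top}=\Xi(i-1,L)$. We obtain $\Xi(i,j)$ from Top by replacing each live block $g_1\cdots g_L$ with a *segment*. The segment consists of a copy of Bot on fresh symbols, with $g_s$ inserted at the front of its $s$th live block for each $s$, followed by the dead block $g_1\cdots g_L$. Symbols of Top are *global* and the others are *local*.

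By induction, every symbol of $\Xi(i,j)$ occurs $i$ times, live blocks have length $j$ and hold exactly the first occurrences, and dead blocks have length at least $c$. Every segment is closed. The non-first occurrences of global symbols form a copy of Top.

**Lemma 4.1** *Let $p,q$ be distinct symbols of $\Xi(i,j)$.*

*(i) If $p$ precedes $q$ in a live block, then no $p$ lies between two occurrences of $q$.*

*(ii) If $p_1<q_1<q_2<p_2<q_3$ are occurrences of $p$ and $q$, then some closed interval made of whole blocks includes $q_2$ but not $p_1$.*

**Proof:** We follow the recursion. Both claims are vacuous in the base cases.

In (i), $q$ is local. If $p$ is local, apply induction to Bot. If $p$ is global, its first occurrence precedes every $q$, and its other occurrences follow the copy of Bot that contains $q$.

For (ii), suppose first that $q$ is local. Then $p_2$ is a non-first occurrence inside the same copy of Bot, so $p$ is local too. Induction gives an interval of Bot. It remains closed, because all inserted letters are first occurrences.

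Now suppose that $q$ is global. Then $q_2$ lies outside every copy of Bot and between two occurrences of $p$, so $p$ is global. The letters $q_2,p_2,q_3$ belong to the copy of Top. Let $G$ be the segment in which $q$ appears.

We claim that $p_1\notin G$. Otherwise $p$ and $q$ share a live block of Top. If $p$ precedes $q$ there, then $q_2p_2q_3$ violates (i) in Top. If $q$ precedes $p$, then $q_1$ is not the first $q$, so $q_2$ lies beyond $G$. Then $q_2$ lies between two occurrences of $p$ in Top, again violating (i).

If $q_2\in G$, then $G$ is the desired interval. Otherwise, map each of the five occurrences to the letter of Top from which it came. No segment includes both $p_1$ and $q_1$, or both $q_1$ and $q_2$, so the five images are distinct and in the same order. Induction gives an interval of Top. Replacing its live blocks by their segments gives the desired interval. □

**Theorem 4.2** *For all $k\geq 0$ and $r\geq 2$ there are $r$-regular, $\tau_k$-free sequences on at most $n$ symbols with length $\Omega(n\alpha(n))$.*

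**Proof:** For $k=0$, take a 2-regular $ababa$-free sequence of length $\Omega(n\alpha(n))$ from [6]. By Lemma 2.1(i), cut it into intervals of constant length with more than $2r$ symbols each. Keep one occurrence of each symbol in each interval and apply Lemma 2.1(ii).

For $k\ge1$, Lemmas 3.1(i) and 4.1(ii) show that $\Xi(i,j)$ is $\tau_k$-free. Set $c=2r$ and let $f_i(x)$ be the number of symbols of $\Xi(i,x)$. Counting live blocks gives $f_1(x)=x$ and $f_i(x)=x\,f_{i-1}^{(x)}(c)$. We claim that $3f_i(x)\le A_i(3x)$ for $x\ge c$. This is clear for $i=1$. Since $3c\le2^c$ and $A_{i-1}(y)\ge2y$, induction gives
$$3f_i(x)\le x\,A_{i-1}^{(x)}(3c)\le A_{i-1}^{(2x+c)}(1)\le A_i(3x).$$
For large $i$ it follows that $f_i(c)\le A_i(A_{i+1}(3))=A_{i+2}(3)$.

Given a large $n$, put $i=\alpha(n)-3$, so that $f_i(c)<n$. Concatenate $\lfloor n/f_i(c)\rfloor$ copies of $\Xi(i,c)$ on disjoint alphabets. The result has length at least $in/2$. It is $\tau_k$-free, because $\tau_k$ cannot be cut into two nonempty parts with disjoint alphabets. All its blocks have length at least $2r$, so Lemma 2.1(ii) removes at most half of its letters. □

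Taking $r=\|\sigma\|$, and reversing if necessary, proves Theorem 1.2(2).

# 5 General Linear Upper Bounds

In this section the width $m$ is a power of two, which we arrange by adding empty columns. Let $T$ be the complete binary tree whose nodes are the dyadic subintervals of $[m]$. An internal node $v$ has height $h(v)=\log_2|v|$, left child $v^L$, and right child $v^R$.

A *right ladder* of *length* $d$ for a row $z$ is a sequence of internal nodes $v_0,\ldots,v_d$ such that $v_{i-1}\subseteq v_i^L$ for $i\geq 1$ and $z$ meets $v_i^R$ for all $i$. *Left ladders* are the mirror images.

**Lemma 5.1** *A row of size at least $2^{2d+1}$ has a left or right ladder of length $d$.*

**Proof:** Walk down from the root, always entering a child that holds at least half of the remaining elements of the row. At least $2d+1$ nodes on the walk have elements of the row in both children. The walk turns the same way at $d+1$ of them, and these form a ladder. □

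Our plan is to show that almost every long right ladder is surrounded by the pieces $U_i,V_i$ of Lemma 3.2. Fix sequences $U,V$ and an integer $r\geq 1$. For nodes $u\subseteq w$, say that $u$ is *wrapped in* $w$ if the system has $r$ copies of $UV$, on pairwise disjoint sets of rows, in each of which all columns lie in $w$, the columns of $U$ lie to the left of $u$, and the columns of $V$ lie to the right of $u$. A right ladder $v_0,\ldots,v_d$ is *good* if $v_0$ is wrapped in $v_d^L$, and *bad* otherwise.

**Lemma 5.2** *Let $F$ be a nonempty finite set such that $F\cup\{UV\}$ is thin. For every $r$ there is a $d\geq 1$ such that, in any $F$-free system of width $m$, only $O(m)$ rows have a bad right ladder of length $d$.*

**Proof:** If $UV$ is empty then every ladder is good, so assume it is not. Let $C,K$ witness the thinness of $F\cup\{UV\}$. Let $l\ge2$ bound the lengths of the members of $F$. Put $p=(2C+2)l$ and $d=2p$. Fix one bad ladder $v_0,\ldots,v_d$ for each row that has one. The *path* of that row is the set of nodes $v$ with $v_0\subseteq v\subseteq v_d$.

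*Clusters.* We partition $T$ into subtrees, working from the top. The root is a *head*. The *cluster* $T_w$ of a head $w$ consists of $w$ and all nodes below $w$ that lie on a path through both $w$ and its parent. Any child of a node of $T_w$ that is not itself in $T_w$ becomes a head.

If a path, followed downward, leaves a cluster, then it enters a head from that head's parent, and all the rest of it lies in the new cluster. So each path meets at most two clusters, and each chosen ladder has $p$ consecutive nodes $w_1\subset\cdots\subset w_p$ in one cluster. Assign the row $z$ to that cluster and pick $x_i\in z\cap w_i^R$. Then $x_1<\cdots<x_p$.

Consider a cluster $T_w$ to which some row is assigned, so that $|T_w|>1$. Call its minimal nodes *marks*, and list them from left to right as $u_1,\ldots,u_s$. Each mark is the bottom node of a bad ladder $v_0,\ldots,v_d$ with $w\subseteq v_d^L$. Hence *no mark is wrapped in $w$*.

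Cut $w$ immediately before each mark. This gives *cells* $Q_0,\ldots,Q_s$, where $Q_0$ may be empty and $Q_j$ begins with $u_j$ for $j\ge1$. A row assigned to $T_w$ is *spread* if its elements $x_1,\ldots,x_p$ lie in at least $2C+3$ cells, and *concentrated* otherwise.

*Spread rows.* A spread row meets at least $C$ cells among $Q_2,\ldots,Q_{s-1}$ whose indices have the same parity. Fix a parity, contract the system to those cells, and suppose that more than $(K+r\|UV\|)s$ rows have size at least $C$.

The contracted system is $F$-free and has width at most $s$. By thinness we can repeatedly find a copy of $UV$ and delete its rows, until we have $rs$ copies on disjoint sets of rows. Each copy has a mark with $U$ on its left and $V$ on its right: take $u_{j+1}$ if $U$ ends in $Q_j$, and $u_1$ if $U$ is empty. Some mark serves $r$ copies and is therefore wrapped in $w$, a contradiction.

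So at most $2(K+r\|UV\|)s$ spread rows are assigned to $T_w$. Since $s\le|T_w|$, there are $O(m)$ spread rows in total.

*Concentrated rows.* A concentrated row has $l$ consecutive elements $x_i,\ldots,x_j$ in one cell, where $j=i+l-1$. Let $y$ be the first column of this cell. No mark begins in $(y,x_j]$. The node $w_i$ belongs to $T_w$ and so contains a mark. Since $w_i$ lies to the left of $x_j$, that mark begins at or before $y$. As $y\le x_i\in w_i$, we get
$$y\in w_i\subseteq w_j^L.$$
Thus $y$ is the last column of $w_j^L$ at which a mark of $T_w$ begins. In particular $y$ is determined by the node $w_j$, which lies in only one cluster.

The nodes $w_i,\ldots,w_{j-1}$ are ancestors of $y$ below $w_j$. So, given $w_j$, there are at most $h(w_j)^{l-1}$ possible tuples $(w_i,\ldots,w_j)$. Fewer than $l$ rows share a tuple. Otherwise $l$ rows would all meet the $l$ disjoint intervals $w_i^R,\ldots,w_j^R$, and the system would contain every sequence of length at most $l$. The total number of concentrated rows is therefore at most
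$$l\sum_{v}h(v)^{l-1}\le lm\sum_{h\ge1}\frac{h^{l-1}}{2^h}=O(m).\qquad\square$$

We cannot choose whether a system has mostly left ladders or mostly right ladders. For this reason the induction uses two forbidden subsequences, one for each direction.

**Theorem 5.3** *If $\rho$ contains no $\tau_k$ and $\lambda$ contains no $\bar\tau_k$, then $\{\rho,\lambda\}$ is thin.*

**Proof:** We use induction on $|\rho|+|\lambda|$. If either sequence is empty then no system avoids it, and there is nothing to prove.

Otherwise let $F=\{\rho,\lambda\}$ and decompose $\rho$ by Lemma 3.2. Each $U_iV_i$ is shorter than $\rho$ and contains no $\tau_k$. By induction $\{U_iV_i,\lambda\}$ is thin, and hence so is $F\cup\{U_iV_i\}$. Let $d_i$ be given by Lemma 5.2 for $U_i,V_i$ and $r=\|\rho\|+1$.

Suppose that a row $z$ of an $F$-free system has a right ladder of length $d_1+\cdots+d_t$. Divide it into consecutive ladders of lengths $d_1,\ldots,d_t$, the $i$th running from $w_{i-1}$ up to $w_i$. Suppose that, for every $i$, the $i$th ladder is good with respect to $U_i,V_i$. We show by induction on $i$ that $w_i$ contains a copy of
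$$U_i\cdots U_1\,q\,V_1\,q\cdots V_i\,q$$
in which $z$ plays $q$.

For $i=0$, use an element of $z\cap w_0^R$. For $i\ge1$, the copy in $w_{i-1}$ uses at most $\|\rho\|$ rows. So one of the $r$ copies of $U_iV_i$ that wrap $w_{i-1}$ in $w_i^L$ avoids all these rows. Add that copy, and then an element of $z\cap w_i^R$. At $i=t$ we obtain a copy of $\rho$, a contradiction.

Hence $z$ has a bad ladder of one of the $t$ kinds. By Lemma 5.2 there are only $O(m)$ such rows. The mirror image of this argument, which decomposes $\bar\lambda$, shows that only $O(m)$ rows have a left ladder of some constant length. By Lemma 5.1, $F$ is thin. □

Theorem 1.2(1) follows by taking $\rho=\lambda=\sigma$ and applying Lemma 2.3. Together with Theorem 4.2 and Lemma 3.3, it shows that $\Phi=\{\tau_k,\bar\tau_k:k\ge0\}$.

# 6 Tight Bounds for the Minimal Sequences

It remains to prove that $\mathrm{Ex}(\tau_k,n)=O(n\alpha(n))$. The case $k=0$ is in [6], so fix $k\ge1$ and write $\tau_k=aUaV$, where $a=a_k$. Let $\tau'$ and $\tau''$ be $\tau_k$ without its first letter and without its last letter, respectively. By Lemma 3.3 and Theorem 5.3, each of $UV$, $\tau'$, and $\tau''$ is thin. Choose $C,K$ such that the inequality $e(S)\le Km$ of Lemma 2.3 holds for each of the three.

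Let $S$ be a $\tau_k$-free system of width $m$ with $n$ nonempty rows. We build a tree of intervals with root $[m]$ and single columns as leaves. Given a node $I$ with $|I|\ge2$, call a row *old* in $I$ if it meets $I$ and has an element to the left of $I$. Call a column of $I$ *marked* if it lies in an old row. Cut $I$ in the middle and on both sides of every marked column. The resulting intervals are the children of $I$. Among any three consecutive children, at least one is a marked column.

Let $\deg(I)$ be the number of children of $I$, and let $\deg_z(I)$ be the number that meet the row $z$. The *spine* of $z$ is the set of nodes $I$ with $\min z\in I$ and $\deg_z(I)\ge2$. Let $N$ be the total size of all spines.

**Lemma 6.1** $|S|=O(n+m+N)$.

**Proof:** Put $e_z(I)=(\deg_z(I)-4C)^+$. We first show that $\sum_ze_z(I)\le2K\deg(I)$.

The old rows, contracted to the children of $I$, form a $\tau'$-free system, since any copy of $\tau'$ would extend to the left. They contribute at most $K\deg(I)$.

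Contract the other rows to the children whose indices lie in one residue class modulo 4. The result is $UV$-free. Indeed, a copy would have a marked column between $U$ and $V$, and an old row through that column would supply both occurrences of $a$. Summing over the four classes, these rows also contribute at most $K\deg(I)$.

Since $\sum_I\deg(I)\le2m$, we have $\sum_{z,I}e_z(I)\le4Km$.

Every element of $z$ other than $\min z$ lies in a child $J$ of a spine node with $\min z\notin J$. The row $z$ is old in $J$, so its elements there lie in distinct children, and $|z\cap J|\le4C+e_z(J)$. This bound also holds when $J$ is a leaf. A spine node $I$ has at most $4C+e_z(I)$ such children. Summing over all rows,
$$|S|\le n+16C^2N+(4C+1)\sum_{z,I}e_z(I).\qquad\square$$

**Lemma 6.2** $N=O((n+m)\alpha(m))$.

**Proof:** Give node $I$ the *rank* $\lceil\log_2|I|\rceil$. Ranks strictly decrease from parent to child. Nodes of rank $h$ are disjoint and have size greater than $2^{h-1}$. So for $s\ge0$ at most $m2^{1-s}$ nodes have rank greater than $s$.

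Let $R_z$ be the set of ranks on the spine of $z$; we ignore rows whose spine is empty. We claim that, for $0\le s<t$,
$$\sum_{z:\ \max R_z>t}\bigl(|R_z\cap(s,t]|-C\bigr)^+\le Km2^{1-s}.\tag{1}$$

Let $M$ be a maximal node of rank at most $t$, and consider the rows in this sum with $\min z\in M$. They contribute nothing unless $M$ has rank greater than $s$. Each of them has an element to the right of $M$, so their restrictions to $M$ form a $\tau''$-free system. Cut $M$ at the right end of each node in $M$ of rank greater than $s$. The number of pieces is at most the number of such nodes. A row $z$ meets at least $|R_z\cap(s,t]|$ pieces, because each spine node holds an element of $z$ to the right of all lower spine nodes. Contracting to the pieces, applying Lemma 2.3, and summing over $M$ proves (1).

Define increasing sequences $\gamma_0,\gamma_1,\ldots$, indexed from 0, as follows. Let $\gamma_0(j)=j$. Let $\gamma_{i+1}$ be the subsequence of $\gamma_i$ that starts at 0 and moves from each of its terms $s$ to the term $s+2$ steps further along $\gamma_i$. Then $\gamma_1(j)\ge2j$ and
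$$\gamma_{i+1}(j+1)\ge\gamma_i(\gamma_{i+1}(j)+2).$$
By induction $\gamma_i(j)\ge A_i(j)$ for $i,j\ge1$. Consequently $\gamma_{i+2}(1)=\gamma_{i+1}(2)\ge\gamma_i(4)\ge A_i(3)$. With $\ell=\alpha(m)+2$, no rank exceeds $\gamma_\ell(1)$.

For a row $z$, let $t_i$ be the largest term of $\gamma_i$ that is less than $\max R_z$. Then $t_0=\max R_z-1$ and $t_\ell=0$. So the $\ell$ intervals $(t_{i+1},t_i]$ cover all of $R_z$ except its maximum. Given $i$ and $t_{i+1}=s$, there are at most $s+2$ possible values of $t_i$. Applying (1) to each nonempty interval that can arise gives
$$N\le n+C\ell n+\ell\sum_{s\ge0}(s+2)Km2^{1-s}=O((n+m)\ell).\qquad\square$$

**Theorem 6.3** $\mathrm{Ex}(\tau_k,n)=O(n\alpha(n))$.

**Proof:** Let $\Sigma$ be $\|\tau_k\|$-regular and $\tau_k$-free on $n$ symbols. Cut it greedily into $m$ maximal $\tau''$-free intervals. Each interval but the last, extended by one letter, contains $\tau''$. The symbol playing $a_0$ cannot occur after that copy, so the extended interval includes the last occurrence of some symbol. Each letter lies in at most two extended intervals, so $m\le2n+1$.

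Since $\tau''$ is linear, the length of each interval is at most a constant times its number of symbols. Thus $|\Sigma|=O(|S|)$ for the system $S$ defined by these intervals. Lemmas 6.1 and 6.2 give $|S|=O(n\alpha(n))$. □

This completes the proof of Theorem 1.2.

# 7 Discussion

Pettie [13] suggested that path compression on balanced trees should underlie every $\Omega(n\alpha(n))$ lower bound for a forbidden subsequence. Theorem 1.2 confirms this in a precise form. Every superlinear $\sigma$ is avoided by the Hart–Sharir sequences, by the sequences of Section 4, or by the reversals of the latter.

Theorem 5.3 also says something about pairs. For all $j,k\ge1$ it gives $\mathrm{Ex}(\{\bar\tau_j,\tau_k\},n)=O(n)$, although each of the two sequences alone has extremal function $\Theta(n\alpha(n))$. We have not classified arbitrary finite sets of forbidden subsequences, and we do not know whether the gap between $n$ and $n\alpha(n)$ persists for them.

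The constants in our linear bounds grow very quickly with $|\sigma|$, and their true growth is unknown. It would also be interesting to have a version of Lemma 5.2 that respects an order on the rows. This might be a route to the conjecture of Pettie and Tardos [17] on linear 0-1 patterns with a single 1 in each column; see [5] for recent progress.

# References

[1] R. Adamec, M. Klazar, and P. Valtr. Generalized Davenport-Schinzel sequences with linear upper bound. *Discrete Math.* 108:219–229, 1992.

[2] R. Bourneuf, J. Cocquet, C. Tang, and S. Thomassé. A polynomial-time approximation algorithm for complete interval minors. arXiv:2505.05997, 2025.

[3] R. Bourneuf and S. Thomassé. Bounded twin-width graphs are polynomially χ-bounded. arXiv:2303.11231, 2023.

[4] P. A. CrowdMath. Bounds on parameters of minimally non-linear patterns. *Electron. J. Combin.* 25(1), 2018. arXiv:1701.00706.

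[5] J. Geneson and S. Pettie. Classification of forbidden 0-1 patterns by their extremal function. arXiv:2611.23333, 2026.

[6] S. Hart and M. Sharir. Nonlinearity of Davenport-Schinzel sequences and of generalized path compression schemes. *Combinatorica* 6:151–177, 1986.

[7] B. Keszegh. On linear forbidden submatrices. *J. Combin. Theory Ser. A* 116:232–241, 2009.

[8] M. Klazar. A general upper bound in extremal theory of sequences. *Comment. Math. Univ. Carolin.* 33, 1992.

[9] M. Klazar. Two results on a partial ordering of finite sequences. *Comment. Math. Univ. Carolin.* 34, 1993.

[10] M. Klazar. Generalized Davenport-Schinzel sequences: results, problems, and applications. *Integers* 2:A11, 2002.

[11] M. Klazar and P. Valtr. Generalized Davenport-Schinzel sequences. *Combinatorica* 14:463–476, 1994.

[12] G. Nivasch. Improved bounds and new techniques for Davenport-Schinzel sequences and their generalizations. *J. ACM* 57, 2010.

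[13] S. Pettie. Sources of superlinearity in Davenport-Schinzel sequences. arXiv:0707.1715, 2007. Journal version: Origins of nonlinearity in Davenport-Schinzel sequences, *SIAM J. Discrete Math.* 25:211–233, 2011.

[14] S. Pettie. Generalized Davenport-Schinzel sequences and their 0-1 matrix counterparts. *J. Combin. Theory Ser. A* 118:1863–1895, 2011.

[15] S. Pettie. On the structure and composition of forbidden sequences, with geometric applications. *Proc. 27th Symposium on Computational Geometry*, 2011.

[16] S. Pettie. Three generalizations of Davenport-Schinzel sequences. *SIAM J. Discrete Math.* 29:2189–2238, 2015.

[17] S. Pettie and G. Tardos. A refutation of the Pach-Tardos conjecture for 0-1 matrices. *Combinatorica* 45, article 59, 2025.

[18] J. Geneson. Extremal functions of forbidden double permutation matrices. *J. Combin. Theory Ser. A* 116:1235–1244, 2009.

[19] M. Sharir. Almost linear upper bounds on the length of general Davenport-Schinzel sequences. *Combinatorica* 7:131–143, 1987.

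[20] R. E. Tarjan. Efficiency of a good but not linear set union algorithm. *J. ACM* 22:215–225, 1975.
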